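\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ak}{\mathfrak{a}}
\newcommand{\bk}{\mathfrak{b}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Lgp}[1]{{}^L#1}
\newcommand{\ups}{\upsilon}
\newcommand{\tta}{{\tilde\tau}}
\newcommand{\temp}{\mathrm{temp}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
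\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ph}{ph}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Stable Transfer Factors for Real Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stable transfer, the local operation underlying Beyond Endoscopy, is defined by an identity of stable tempered characters. Arthur and Langlands asked for a description of it in terms of stable orbital integrals. We solve this problem over the real numbers, for all connected reductive groups $H$ and $G$ with $G$ quasisplit and all tempered $L$-homomorphisms $\Lgp{H}\to\Lgp{G}$ with finite kernel. The transfer is an explicit singular integral. Its kernel, the stable transfer factor, is a finite sum of boundary values of rational functions, multiplied by characters and by delta functions in the split directions. Apart from these delta functions, its singularities lie on an explicit algebraic set. The main step is a closed form of Fourier inversion for stable orbital integrals. Special cases include a Gelfand--Graev formula for every simply connected quasisplit group with discrete series, and a Cauchy kernel for every symmetric power of $\GL_2$.
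\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

In Langlands's program of Beyond Endoscopy \cite{Lan04,Lan13,Art17}, functoriality is to be detected by comparing stable trace formulas on different groups. Such a comparison needs a correspondence of test functions at each place. The correspondence is easy to specify spectrally, but the trace formula can exploit it only if it is also known geometrically. In the theory of endoscopy this information is carried by transfer factors, which were first constructed for real groups by Shelstad. The purpose of this paper is to provide it for real groups and a general $L$-homomorphism.

Let $H$ and $G$ be connected reductive groups over $\RR$, with $G$ quasisplit, and let $\xi:\Lgp{H}\to\Lgp{G}$ be a tempered $L$-homomorphism with finite kernel. We follow the conventions of \cite{Sun25}. Thus $\Cc(G)$ is the Harish-Chandra Schwartz space, $f^G$ is the normalised stable orbital integral of $f\in\Cc(G)$, and $\Theta_\phi$ is the sum of the characters in the packet of a tempered parameter $\phi$. We say that $f\in\Cc(G)$ and $h\in\Cc(H)$ \emph{match} if
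\begin{equation}\label{eq:match}
\Theta_\phi(h)=\Theta_{\xi\circ\phi}(f)\qquad\text{for all }\phi\in\Phi_\temp(H).
\end{equation}
Sunohara proved that every $f$ matches some $h$, and that $h^H$ is determined by $f^G$ \cite{Sun25}. (He takes $\xi$ to be injective; see Remark~\ref{rem:existence}.) The stable transfer operator is defined by $\Tc_\xi f^G=h^H$.

The following problem was raised for real groups by Arthur \cite[\S10]{Art08} and in general by Langlands \cite{Lan13}. It is singled out in \cite[\S1]{Sun25} as what remains to be understood for applications to the trace formula.

\begin{question}\label{question}
How are the values of $\Tc_\xi f^G$ expressed in terms of the values of $f^G$? That is, what is the kernel of $\Tc_\xi$, the \emph{stable transfer factor}, and where is it singular?
\end{question}

Few cases are known. For $G=\SL_2$ and $H$ a torus, the kernel is given by a formula of Gelfand and Graev \cite{GG63}, which was taken up in \cite{Lan13,Sak22,LN24}. Johnstone treated certain elliptic tori in $p$-adic general and special linear groups of prime degree \cite{Joh22}, and Johnstone and Luo obtained a formula for the symmetric powers of $\GL_2(\CC)$ \cite{JL20}. Sunohara gives formulas when both groups are tori, when both are complex, and when $H$ is a Levi subgroup \cite[\S5.3]{Sun25}. He has also reported work in progress on transfer from real groups to tori \cite{Sun}. In general the kernel has been written as an integral over $\Phi_\temp(H)$ \cite{Won26,Sun25}, but this integral has not been evaluated. Shelstad has sketched an approach to the real case, with examples for $\SL_2$ \cite{She21}, and has announced a general treatment which to our knowledge has not appeared.

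We answer Question~\ref{question} for all $H$, $G$ and $\xi$. It is enough to compute $h^H(s)$ for elliptic $s$. Indeed, any regular $s$ is elliptic in some Levi subgroup $L$ of $H$, and by parabolic descent $h^H(s)$ is the value at $s$ of the transfer of $f$ along $\Lgp{L}\to\Lgp{H}\to\Lgp{G}$.

Let $S$ and $T$ be the complex universal Cartan subgroups of $H$ and $G$. The restriction of $\xi$ to maximal tori is dual to a surjection $p:T\to S$. The maximal tori of $H$ give real forms $S_\tau$ of $S$, indexed by a finite partially ordered set $\Ic_H$ of involutions, and likewise we have real forms $T_\ups$ of $T$ for $\ups\in\Ic_G$. To each $\tau\in\Ic_H$ the homomorphism $\xi$ attaches some $\tta\in\Ic_G$ for which $p:T_\tta\to S_\tau$ is defined over $\RR$. Let $\nu:H\to Q$ be the maximal split quotient torus, and put
\[
T_\ups(\RR)_s=\{t\in T_\ups(\RR):\nu(p(t))=\nu(s)\}.
\]
Let $\ch_\lambda$ be the character of the algebraic representation of $H$ of highest weight $\lambda$. The main theorem is the following.

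\begin{theorem}\label{mainthm}
Let $f\in\Cc(G)$ and let $s\in H(\RR)$ be regular and elliptic. Then
\begin{equation}\label{eq:main}
(\Tc_\xi f^G)(s)=|D^H(s)|^{1/2}\lim_{r\to1^-}\ \sum_{\tau\in\Ic_H}\ \sum_{\ups\le\tta}\ \int_{T_\ups(\RR)_s}\Delta_\tau(t)\,K^r_{\ups\tau}(s,t)\,f^G(t)\,dt,
\end{equation}
where
\begin{equation}\label{eq:K}
K^r_{\ups\tau}(s,t)=\sum_{\Psi}e_{\ups\tta}(t,\Psi)\sum_{\lambda\in\Lambda_\tau(\Psi)}r^{|\lambda|}\,\ch_\lambda(s^{-1})\,\lambda(p(t)).
\end{equation}
Terms with $\Delta_\tau(t)e_{\ups\tta}(t,\Psi)=0$ are omitted. For $0<r<1$ the sums and integrals converge absolutely, and each inner sum in \eqref{eq:K} is a rational function of $r$, $s$ and $p(t)$.
\end{theorem}

Every ingredient is elementary. The index $\Psi$ runs over the positive systems of imaginary roots of $T_\tta$. The integer $e_{\ups\tta}(t,\Psi)$ is a finite sum of signs \eqref{eq:e}. The factor $\Delta_\tau(t)$ is locally an exponential function of $t$ times another such sum \eqref{eq:Delta}. The set $\Lambda_\tau(\Psi)$ consists of the dominant weights of $H$, modulo characters of $Q$, in a polyhedron cut out by weights of $\widehat H$ on $\widehat{\mathfrak g}$ \eqref{eq:Lambda}. The integer $|\lambda|$ is a height \eqref{eq:height}.

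Our second theorem concerns the singularities of the kernel. By an \emph{exponential function} on an open subset of $T_\ups(\RR)$ we mean an eigenfunction of all invariant vector fields. The edges of the above polyhedra give a finite set $\Bc$ of non-trivial characters of $\ker(\nu|_S)$, defined in \S\ref{sec:rational}.

\begin{theorem}\label{singthm}
Let $S_{\tau_0}$ be an elliptic maximal torus of $H$, let $\ups\in\Ic_G$, and let $\Kc$ be the Schwartz kernel of $\Tc_\xi$ on $S_{\tau_0}(\RR)_\reg\times T_\ups(\RR)_\reg$. Let $\Pc$ be the set of $(s,t)$ such that
\[
\nu(p(wt))=\nu(s)\quad\text{and}\quad\beta\bigl(p(wt)/w's\bigr)=1
\]
for some $w\in W_G$, $w'\in W_H$ and $\beta\in\Bc$. On the complement of $\Pc$,
\[
\Kc(s,t)=\sum_\varphi\Theta_\varphi(s,t)\,\delta\bigl(\varphi(t)/\nu(s)\bigr).
\]
Here $\varphi$ runs over the $\RR$-homomorphisms $T_\ups\to Q$ of the form $\nu\circ p\circ w$, $\delta$ is the delta function on $Q(\RR)$, and $\Theta_\varphi$ is real analytic. For $t$ in a given connected component of $T_\ups(\RR)_\reg$, the function $|D^H(s)|^{-1/2}\Theta_\varphi(s,t)$ is given by a single finite sum of rational functions of $(s,t)$ with exponential functions of $t$ as coefficients.
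\end{theorem}

If $H$ is semisimple then $Q=1$, and the theorem says that $\Kc$ is a real analytic function off $\Pc$. The same kernel expresses $\Theta_{\xi\circ\phi}$ in terms of $\Theta_\phi$, as in the original formula of Gelfand and Graev (Corollary~\ref{cor:characters}).

The proof passes through maximal tori. Harish-Chandra's character formula leads from $f^G$ to the tori $T_\tta$, and on tori $\xi$ acts by integration over the fibres of $p$. The difficulty is to return from the tori $S_\tau$ to $H$. The inversion formulas of Herb \cite{Her83} and Bouaziz \cite{Bou95} do this by integrals over the continuous spectrum. We prove a different form of inversion, Theorem~\ref{thm:inversion}, in which the continuous spectrum enters only through integer-valued weights $d_\tau$ on the tori. These weights are discrete series constants with their two arguments interchanged, and they can be pulled back along $p$. We were guided here by Clozel's formula for compact traces on $p$-adic groups \cite{Clo90}, and we use the description of discrete series constants due to Goresky, Kottwitz and MacPherson \cite{GKM97}.

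The sum \eqref{eq:main} is not free of cancellation, and $\Pc$ is only an upper bound for the polar set. Our methods are archimedean, and we prove nothing about $p$-adic groups.

Section~\ref{sec:notation} fixes notation. Section~\ref{sec:characters} puts the known formulas for stable tempered characters in the form that we need. Section~\ref{sec:inversion} proves the inversion formula. Section~\ref{sec:transfer} proves Theorems~\ref{mainthm} and~\ref{singthm} and ends with examples.

\section{Notation and conventions}\label{sec:notation}

In Sections~\ref{sec:notation}--\ref{sec:inversion}, $G$ is any connected reductive group over $\RR$, not necessarily quasisplit.

\subsection{Maximal tori}
Let $T$ be the group of complex points of the universal Cartan subgroup of $G$. We write $X$ for its character group, $R\supseteq R^+$ for the roots and positive roots, $\rho$ for the half sum of $R^+$, and $W=W_G$ for the Weyl group. Let $V=X_*(T)\otimes\RR$. Every $t\in T$ is uniquely of the form $t=t^u\exp(\log t)$, where $\log t\in V$ and $t^u$ lies in the maximal compact subgroup of $T$.

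A maximal torus of $G$ over $\RR$, together with a complex Borel subgroup containing it, determines a real form $T_\tau$ of $T$. Here $\tau$ is an automorphism of $X$ with $\tau^2=1$, and
\[
T_\tau(\RR)=\{t\in T:(\tau\lambda)(t)=\overline{\lambda(t)}\text{ for all }\lambda\in X\}.
\]
Let $\Ic=\Ic_G$ be the set of involutions obtained in this way. It is stable under conjugation by $W$ and lies in a single coset of $W$. If $G$ is quasisplit, it contains every involution in that coset \cite[\S2]{Kot82}. We identify $V$ with its dual by an inner product invariant under $W$ and $\Ic$.

Let $\ak_\tau$ and $\bk_\tau$ be the $+1$ and $-1$ eigenspaces of $\tau$ on $V$. Roots in $\ak_\tau$ are called $\tau$-real, and roots in $\bk_\tau$ are called $\tau$-imaginary. Put $\Psi_\tau=R^+\cap\bk_\tau$. For any positive system $\Psi$ in $R\cap\bk_\tau$, let $\rho_\Psi$ be its half sum, and let $\rho_\tau=\rho_{\Psi_\tau}$. The subspace $\ak_G$ of $\ak_\tau$ orthogonal to $R$ is independent of $\tau$. Let $\ak_\tau^G$ be its orthogonal complement in $\ak_\tau$. We call $\tau$ \emph{elliptic} if $\ak_\tau^G=0$. There is at most one elliptic involution, and we denote it by $\tau_0$.

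For $v\in\ak_\tau$, the centraliser $L_v$ of $v$ is a Levi subgroup of $G$. We identify its universal Cartan subgroup with $T$, taking $R^+\cap v^\perp$ as the positive roots. Two hyperbolic elements of the real Lie algebra of $G$ that are conjugate under $G(\CC)$ are conjugate under $G(\RR)$. Therefore
\begin{equation}\label{eq:Levi}
\Ic_{L_v}=\{\ups\in\Ic:\ups v=v\}.
\end{equation}
For generic $v\in\ak_\tau$ we write $M_\tau=L_v$. The torus $T_\tau$ is elliptic in $M_\tau$. Let $q_\tau$ be half the dimension of the symmetric space of the derived group of $M_\tau$.

Write $\ups\le\tau$ if $\ak_\ups\supseteq\ak_\tau$, so that $\Ic_{M_\tau}=\{\ups:\ups\le\tau\}$. In this case $\tau\ups\in W$ acts by $-1$ on $\ak_\ups\cap\bk_\tau$ and trivially on its orthogonal complement.

\subsection{Characters of tori}
Define
\[
C_\tau=\exp(i\bk_\tau),\qquad T_\tau^\flat=T_\tau(\RR)\times\exp(\bk_\tau),\qquad \overline T_\tau=T_\tau(\RR)/C_\tau=T_\tau^\flat/C_\tau\exp(\bk_\tau).
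\]
Thus $C_\tau$ is a compact torus, and $T_\tau^\flat$ is the group of $t\in T$ with $t^u\in T_\tau(\RR)$. We regard functions on $\overline T_\tau$ as functions on $T_\tau^\flat$.

For a quasicharacter $\chi$ of $T_\tau(\RR)$, define $\mu_\chi\in\bk_\tau$ by $\chi(\exp iY)=e^{i(\mu_\chi,Y)}$ for $Y\in\bk_\tau$. We always extend $\chi$ to $T_\tau^\flat$ by
\[
\chi(t\exp Y)=\chi(t)e^{(\mu_\chi,Y)}.
\]
This is compatible with products and with pullback along $\RR$-homomorphisms, and an algebraic character extends to itself. Put $\mu(\chi)=\mu_\chi+\rho_\tau$. We call $\chi$ \emph{regular} if $\mu(\chi)$ is orthogonal to no $\tau$-imaginary root.

For $\ups\le\tau$, let $T_\ups(\RR)^\tau$ be the product of $Z_{M_\tau}(\RR)$ with the image of $T_{\ups,\mathrm{sc}}(\RR)$, where $T_{\ups,\mathrm{sc}}$ is the preimage of $T_\ups$ in the simply connected cover of the derived group of $M_\tau$. It is an open subgroup of $T_\ups(\RR)$, it is contained in $T_\tau^\flat$, and $T_\tau(\RR)^\tau=T_\tau(\RR)$.

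Write $\ph(z)=z/|z|$, and define
\[
b(t)=\frac{|D^G(t)|^{1/2}}{\prod_{\alpha\in R^+}(1-\alpha(t)^{-1})}=e^{(\rho,\log t)}\prod_{\alpha\in R^+}\ph(1-\alpha(t)^{-1})^{-1}.
\]
Let $b_\tau$ be the same function for $M_\tau$. On each component of $T_\ups(\RR)_\reg$ the function $b$ is an exponential function with exponent $\rho$. Weyl's character formula reads
\begin{equation}\label{eq:Weyl}
|D^G(t)|^{1/2}\ch_\lambda(t)=\sum_{w\in W}b(wt)\lambda(wt).
\end{equation}

\subsection{Stable orbital integrals}\label{sec:orbital}
For $f\in\Cc(G)$ we regard $f^G$ as a $W$-invariant function on the strongly regular part of $\coprod_{\ups\in\Ic}T_\ups(\RR)$. It is defined using a $W$-invariant family of Haar measures $dt$, and the measure $f^G(t)\,dt$ does not depend on this choice. For a stable tempered character $\Theta$, or any stable virtual character if $f$ has compact support, the stable Weyl integration formula is
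\begin{equation}\label{eq:integration}
\Theta(f)=\frac1{|W|}\sum_{\ups\in\Ic}\int_{T_\ups(\RR)}f^G(t)|D^G(t)|^{1/2}\Theta(t)\,dt.
\end{equation}
We use the following standard facts (see \cite{HC75} and \cite[\S4.1]{Sun25}).
\begin{enumerate}
\item $|f^G(t)|\ll(1+\|\log t\|)^{-N}$ for every $N$.
\item On the maximal tori of a Levi subgroup $L$, the function $f^G$ is the stable orbital integral of an element of $\Cc(L)$, and this descent is transpose to parabolic induction.
\item Consequently $f^G$ extends continuously to the set of $t\in T_\ups(\RR)$ at which no $\ups$-imaginary root equals $1$. We use this extension without comment.
\item The centre $\Sym(V_\CC)^W$ of the enveloping algebra acts on $f^G$ by the corresponding constant coefficient differential operators.
\end{enumerate}

\subsection{Sums of signs}
Let $\ak$ be a subspace of $V$ and let $\Sigma$ be a finite set of non-zero vectors in $\ak$. Put
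\[
\epsilon_\Sigma(v)=(-1)^{\#\{\alpha\in\Sigma\,:\,(\alpha,v)<0\}}.
\]
The hyperplanes $\alpha^\perp$ partition $\ak$ into relatively open cones $F$ of various dimensions, on each of which $\epsilon_\Sigma$ is constant. For $y\in V$ define
\begin{equation}\label{eq:c}
c_\ak(\Sigma,y)=\sum_{F\,:\,(y,\cdot)\ge0\text{ on }F}(-1)^{\dim F}\epsilon_\Sigma(F).
\end{equation}
This equals $1$ if $\ak=0$. As a function of $y$, it is locally constant off finitely many hyperplanes $v^\perp$ with $0\ne v\in\ak$.

Let $\Eu$ be the compactly supported Euler characteristic, viewed as a linear form on the span of the characteristic functions of polyhedral cones. It equals $(-1)^{\dim F}$ on a relatively open cone $F$, and it vanishes on every closed cone that is not a subspace. Let $1_y$ be the characteristic function of $\{v:(y,v)\ge0\}$. If $(y,\cdot)$ takes a negative value on $F$, then $\Eu(1_F1_y)=0$. Hence
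\begin{equation}\label{eq:Euler}
c_\ak(\Sigma,y)=\Eu(1_\ak\,1_y\,\epsilon_\Sigma).
\end{equation}
The next two lemmas are essentially contained in \cite{GKM97}.

\begin{lemma}\label{lem:vanish}
Suppose that some $x\in\ak$ satisfies $(y,x)>0$ and $(\alpha,x)\ge0$ for all $\alpha\in\Sigma$. Then $c_\ak(\Sigma,y)=0$.
\end{lemma}

\begin{proof}
We have $\epsilon_\Sigma=\prod_{\alpha\in\Sigma}(2\cdot1_\alpha-1)$. On expanding the product, $1_\ak1_y\epsilon_\Sigma$ becomes a combination of characteristic functions of closed cones that contain $x$ but not $-x$.
\end{proof}

Suppose now that $\Sigma$ is a positive system in a root system which spans $\ak$ and whose Weyl group contains $-1$, and that $y$ is orthogonal to no root. Harish-Chandra's stable discrete series constants $\bar c_\ak(\Sigma,y)$ have the following properties \cite[\S4]{Art89}, \cite[\S3]{GKM97}. They equal $1$ if $\ak=0$. They depend only on the Weyl chamber of $y$. They vanish if $\ak\ne0$ and $y$ is $\Sigma$-dominant. Finally, for $\alpha$ simple in $\Sigma$,
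\begin{equation}\label{eq:wall}
\bar c_\ak(\Sigma,y)+\bar c_\ak(s_\alpha\Sigma,y)=2\,\bar c_{\ak\cap\alpha^\perp}(\Sigma\cap\alpha^\perp,y).
\end{equation}

\begin{lemma}\label{lem:HC}
In this situation $c_\ak(\Sigma,y)=\bar c_\ak(\Sigma,y)$.
\end{lemma}

\begin{proof}
Off $\alpha^\perp$ we have $\epsilon_\Sigma+\epsilon_{s_\alpha\Sigma}=0$. On $\alpha^\perp$ both signs equal $\epsilon_{\Sigma\cap\alpha^\perp}$, because $s_\alpha$ pairs off the other roots of $\Sigma\setminus\{\alpha\}$. So $c$ satisfies \eqref{eq:wall}, by \eqref{eq:Euler}. By induction on $\dim\ak$, the difference $c-\bar c$ changes sign when $\Sigma$ is replaced by $s_\alpha\Sigma$. It vanishes when $y$ is $\Sigma$-dominant, by Lemma~\ref{lem:vanish}.
\end{proof}

\section{Stable Characters}\label{sec:characters}

\subsection{Parameters attached to tori}
We identify $\widehat T$ with the maximal torus in a fixed pinning of $\widehat G$. For $\tau\in\Ic$ let
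\[
\iota_\tau:\Lgp{T_\tau}\longrightarrow\Lgp{M_\tau}\longrightarrow\Lgp{G}
\]
be the following embedding. The first map is the one attached by Langlands to $\Psi_\tau$ \cite{Lan89}. It sends $z\in\CC^\times\subseteq W_\RR$ to $(z/\bar z)^{\rho_\tau}\rtimes z$, and it sends $j$ to $n\rtimes j$, where $n$ lies in the derived group of $\widehat M_\tau$ and represents the longest element of its Weyl group. The second map is the canonical embedding, conjugated so that $\iota_\tau$ is the identity on $\widehat T$. The image of $\iota_\tau$ consists of all elements of $\Lgp{G}$ that normalise $\widehat T$ and act on it through $W_\RR\to\{1,\tau\}$.

For a quasicharacter $\chi$ of $T_\tau(\RR)$, let $\phi(\tau,\chi)$ be the composite of its parameter with $\iota_\tau$. The elements of $\Phi_\temp(G)$ are the classes of the $\phi(\tau,\chi)$ with $\chi$ unitary and regular. If $G$ is quasisplit, then $\phi(\tau,\chi)$ lies in $\Phi_\temp(G)$ for every unitary $\chi$.

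\subsection{The character formula}
For $t\in T_\ups(\RR)$ put
\[
R_\ups^>(t)=\{\alpha\in R\cap\ak_\ups:\alpha(t)>1\}.
\]
Let $\ups\le\tau$, let $\Psi$ be a positive system of $\tau$-imaginary roots, and let $t\in T_\ups(\RR)$ be regular in $M_\tau$. Define
\begin{equation}\label{eq:e}
e_{\ups\tau}(t,\Psi)=
\begin{cases}
(-1)^{|\Psi_\tau\setminus\Psi|}\,c_{\ak_\ups\cap\bk_\tau}\bigl(R_\ups^>(t)\cap\bk_\tau,\ \rho_\Psi\bigr)&\text{if }t\in T_\ups(\RR)^\tau,\\
0&\text{otherwise.}
\end{cases}
\end{equation}
This is locally constant in $t$ and depends only on $M_\tau$. For $t\in T_\ups(\RR)^\tau$ the hypotheses of Lemma~\ref{lem:HC} hold \cite[\S4]{GKM97}, so $\rho_\Psi$ may be replaced by any strictly $\Psi$-dominant vector. Apply Lemma~\ref{lem:vanish}, with $x$ the projection of $\log t$ to $\bk_\tau$, and pass to the closure of the chamber. We obtain
\begin{equation}\label{eq:decay}
e_{\ups\tau}(t,\Psi)\ne0\quad\Longrightarrow\quad(\mu,\log t)\le0\ \text{ for all weakly $\Psi$-dominant $\mu\in\bk_\tau$}.
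\end{equation}

For a function $u$ on $T_\tau^\flat$ put
\[
J_{\tau,\Psi}(f,u)=(-1)^{q_\tau}\sum_{\ups\le\tau}\int_{T_\ups(\RR)^\tau}f^G(t)\,e_{\ups\tau}(t,\Psi)\,b_\tau(t)\,u(t)\,dt.
\]
If $\chi$ is unitary, then $|b_\tau(t)\chi(t)|=e^{(\mu(\chi),\log t)}$. If also $\mu(\chi)$ is weakly $\Psi$-dominant, then $e_{\ups\tau}b_\tau\chi$ is bounded by \eqref{eq:decay}, and $J_{\tau,\Psi}(f,\chi)$ converges absolutely. The following theorem collects results of Harish-Chandra, Langlands, Knapp--Zuckerman and Shelstad.

\begin{theorem}\label{thm:character}
Let $\chi$ be a quasicharacter of $T_\tau(\RR)$ with $\mu(\chi)$ weakly $\Psi$-dominant.
\begin{enumerate}
\item If $\chi$ is regular, the distribution $f\mapsto J_{\tau,\Psi}(f,\chi)$ on $C_c^\infty(G(\RR))$ is the character induced from the packet of essentially square-integrable representations of $M_\tau(\RR)$ attached to $\chi$.
\item Let $\chi$ be unitary, and assume that $\chi$ is regular or that $G$ is quasisplit. Then $\Theta_{\phi(\tau,\chi)}(f)=J_{\tau,\Psi}(f,\chi)$ for all $f\in\Cc(G)$.
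\end{enumerate}
\end{theorem}

\begin{proof}
We explain how to read this off from the literature. By parabolic descent we may assume $G=M_\tau$. Suppose that we use $\Psi$ in place of $\Psi_\tau$ to define $\iota_\tau$ and $b_\tau$, and multiply $\chi$ by the algebraic character $\rho_\tau-\rho_\Psi$. This does not change the parameter, and it multiplies $b_\tau\chi$ by $(-1)^{|\Psi_\tau\setminus\Psi|}$. So we may assume $\Psi=R^+$.

If $\chi$ is regular, the packet is that of \cite{Lan89}. By Lemma~\ref{lem:HC}, Harish-Chandra's formula for its stable character \cite{HC65}, \cite[\S4]{Art89}, \cite[\S4]{GKM97} is
\[
|D^G(t)|^{1/2}\Theta(t)=(-1)^{q_\tau}\sum_{w\in W}e_{w\ups w^{-1},\tau}(wt,R^+)\,b(wt)\,\chi(wt),\qquad t\in T_\ups(\RR)_\reg.
\]
If $\chi$ is singular, the packet consists of those limits of discrete series attached to the $W$-conjugates of $(\chi,\Psi)$, modulo the real Weyl group, that are non-zero \cite[\S4.3]{She82}, \cite[\S6]{She15}. These are irreducible and pairwise inequivalent \cite[\S1]{KZ82}. Their characters are obtained from those of the discrete series by translation to the wall, which keeps the constants \cite{Zuc77}. So the same formula holds. In both cases we conclude by \eqref{eq:integration}.
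\end{proof}

\section{Stable Fourier Inversion}\label{sec:inversion}

The integral $J_{\tau,\Psi}$ involves all the tori $T_\ups$ with $\ups\le\tau$. In this section we find a combination of these integrals in which only the elliptic torus survives.

\subsection{The inversion weights}
Let $P_\tau$ be the set of unordered pairs of distinct positive roots of the form $\{\alpha,-\tau\alpha\}$, and let $k_\tau=|P_\tau|$. For $t\in T_\tau^\flat$ the two members of a pair take the same value at $t^u$. Define a quasicharacter of $T_\tau(\RR)$ by
\[
\eta_\tau(t)=e^{(\rho,\log t)}\prod_{\{\alpha,-\tau\alpha\}\in P_\tau}\alpha(t^u).
\]
Then $\mu(\eta_\tau)$ is half the sum of the positive roots $\alpha$ with $\tau\alpha<0$. This is $\frac12(\rho-\tau\rho)$, the projection of $\rho$ to $\bk_\tau$. Hence $\mu(\lambda\eta_\tau)$ is strictly $\Psi_\tau$-dominant for every dominant $\lambda\in X$, and $|b_\tau\eta_\tau|=|b|$ on $T_\tau^\flat$.

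For $t\in T_\tau^\flat$ the $\tau$-real roots take real values at $t$. Put
\begin{equation}\label{eq:d}
R_\tau^+(t)=\{\alpha\in R^+\cap\ak_\tau:\alpha(t)>0\},\qquad d_\tau(t)=c_{\ak_\tau^G}\bigl(R_\tau^+(t),\ \log t\bigr).
\end{equation}
In \eqref{eq:e} the element $t$ chooses the positive system and a dominant weight chooses the half-space. In \eqref{eq:d} it is the other way round. The function $d_\tau$ factors through $\overline T_\tau$ and is invariant under $\exp\ak_G$. Let $\log_\tau t$ be the projection of $\log t$ to $\ak_\tau^G$. Lemma~\ref{lem:vanish}, with $x$ the projection of $\lambda+\rho$ to $\ak_\tau^G$, gives
\begin{equation}\label{eq:ddecay}
d_\tau(t)\ne0\quad\Longrightarrow\quad(\lambda+\rho,\log_\tau t)\le0\ \text{ for all dominant }\lambda.
\end{equation}

For regular $t\in T_\ups(\RR)^\tau$ put
\[
\zeta_\tau(t)=(-1)^{k_\tau}\frac{b_\tau(t)\eta_\tau(t)}{b(t)}=\prod_{\{\alpha,-\tau\alpha\}\in P_\tau}\bigl(-\alpha(t^u)\bigr)\prod_{\alpha\in R^+\setminus\Psi_\tau}\ph(1-\alpha(t)^{-1})
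\]
and $m_{\ups\tau}(t)=\zeta_\tau(t)e_{\ups\tau}(t,\Psi_\tau)$. We extend $m_{\ups\tau}$ by zero to $T_\ups(\RR)_\reg$. By definition,
\begin{equation}\label{eq:Jm}
(-1)^{k_\tau+q_\tau}J_{\tau,\Psi_\tau}(f,\eta_\tau u)=\sum_{\ups\le\tau}\int_{T_\ups(\RR)}f^G\,m_{\ups\tau}\,b\,u\,dt.
\end{equation}
A superscript $L$ will indicate that an object is formed for a Levi subgroup $L$.

\begin{lemma}\label{lem:signs}
Let $\ups\le\tau$, let $t\in T_\ups(\RR)^\tau$ be regular, and let $v\in\ak_\tau$. Then
\[
\zeta_\tau(t)\,\epsilon_{R_\tau^+(t)}(v)=\zeta_\tau^{L_v}(t)\,\epsilon_{R_\ups^>(t)}(v).
\]
\end{lemma}

\begin{proof}
Let $N=\{\alpha\in R:(\alpha,v)>0\}$ and $Z=\{\alpha\in R^+:(\alpha,v)<0\}$. The set $N$ is obtained from $R^+\setminus v^\perp$ by changing the signs of the roots in $Z$. Since $1-x^{-1}=-x^{-1}(1-x)$, we have
\[
\prod_{\alpha\in R^+\setminus v^\perp}\ph(1-\alpha(t)^{-1})=\prod_{\alpha\in N}\ph(1-\alpha(t)^{-1})\ \prod_{\alpha\in Z}\bigl(-\alpha(t^u)^{-1}\bigr).
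\]
The set $N$ is stable under $\ups$. An orbit of size two contributes $1$ to the product over $N$, and an $\ups$-real root contributes $-1$ exactly when $0<\alpha(t)<1$. So the product over $N$ is $\epsilon_{R_\ups^>(t)}(v)$.

Each pair in $P_\tau\setminus P_\tau^{L_v}$ has exactly one member in $Z$, and these members are the $\alpha\in Z$ with $\tau\alpha<0$. In the ratio $\zeta_\tau/\zeta_\tau^{L_v}$, the factor $-\alpha(t^u)$ of such a pair cancels the factor of $\alpha$ in the product over $Z$. The rest of $Z$ is stable under $\tau$. As $t^u\in T_\tau(\RR)$, an orbit of size two contributes $1$, and a $\tau$-real root contributes $-\sgn\alpha(t)$. The product of these last signs is $\epsilon_{R_\tau^+(t)}(v)$.
\end{proof}

For generic $v$ we have $\zeta_\tau^{L_v}=1$. Hence $\zeta_\tau$ is a locally constant sign. If moreover $\ups=\tau$ and $|\alpha(t)|>1$ for all positive real roots $\alpha$, then $R_\tau^+(t)=R_\tau^>(t)$, and so $\zeta_\tau(t)=1$.

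\subsection{Two identities}
The first identity is a form of Zuckerman's expression for the trivial character in terms of standard characters (cf.\ \cite{Vog81}). We prove it because we need the exact signs and twists.

\begin{proposition}\label{prop:Zuckerman}
For $\ups\in\Ic$ and $t\in T_\ups(\RR)_\reg$ we have $\sum_{\tau\ge\ups}m_{\ups\tau}(t)=1$.
\end{proposition}

\begin{proof}
Let $n$ be the locally constant function on $\coprod_\ups T_\ups(\RR)_\reg$ equal to $1-\sum_{\tau\ge\ups}m_{\ups\tau}$ on $T_\ups(\RR)_\reg$. Consider the distribution
\[
\Xi(f)=\sum_\ups\int_{T_\ups(\RR)}f^G\,n\,b\,dt=\int_{G(\RR)}f-\sum_\tau(-1)^{k_\tau+q_\tau}J_{\tau,\Psi_\tau}(f,\eta_\tau),
\]
where the second equality follows from \eqref{eq:Weyl}, \eqref{eq:integration} and \eqref{eq:Jm}. By Theorem~\ref{thm:character}(1), it is a virtual character with infinitesimal character $\rho$. As a function,
\[
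|D^G(t)|^{1/2}\Xi(t)=\sum_{w\in W}n(wt)b(wt).
\]
The terms are locally exponential functions with the distinct exponents $w^{-1}\rho$. So it suffices to show that $\Xi=0$.

Suppose not. Since $\rho$ is regular, $\Xi$ is a combination with non-zero coefficients of characters induced from pairwise non-conjugate pairs $(M_i,\sigma_i)$, with $\sigma_i$ essentially square-integrable \cite{Vog81}. Choose $i$ with $\dim\ak_{M_i}$ minimal, and let $T_\ups$ be an elliptic maximal torus of $M_i$. On $T_\ups(\RR)$ only the terms with $M_j$ conjugate to $M_i$ are non-zero. Essentially square-integrable characters of $M_i(\RR)$ are linearly independent on the elliptic torus. The formula for induced characters therefore shows that $|D^G|^{1/2}\Xi/b_\ups$ is a non-zero linear combination of quasicharacters of $T_\ups(\RR)$. This holds for every $W$-conjugate of $\ups$, so we may assume that $n$ is not identically zero on $T_\ups(\RR)$.

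Separating exponents, we find that $nb/b_\ups=(-1)^{k_\ups}n\zeta_\ups\eta_\ups$ is a combination of quasicharacters with the same differential as $\eta_\ups$. Hence $n\zeta_\ups$ is constant on each connected component of $T_\ups(\RR)$.

Let $\rho'$ be the projection of $\rho$ to $\ak_\ups$. Each component contains regular elements $t$ with $\log t$ arbitrarily close to $\rho'$. For these, $|\alpha(t)|>1$ for all positive real roots, so $m_{\ups\ups}(t)=\zeta_\ups(t)=1$. Let $\tau>\ups$. Then $(\mu(\eta_\tau),\rho')$ is the squared length of the projection of $\rho$ to $\ak_\ups\cap\bk_\tau$. It is positive, because $\tau\ups\in W\setminus\{1\}$ does not fix $\rho$. Thus $m_{\ups\tau}(t)=0$ by \eqref{eq:decay}, and $n(t)=0$. So $n$ vanishes on every component, a contradiction.
\end{proof}

\begin{proposition}\label{prop:inverse}
Let $t\in T_\ups(\RR)_\reg$. Then
\[
\sum_{\tau\ge\ups}d_\tau(t)\,m_{\ups\tau}(t)=
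\begin{cases}1&\text{if $\ups$ is elliptic},\\0&\text{if }\log t\notin\ak_G.\end{cases}
\]
\end{proposition}

\begin{proof}
Let $v\in\ak_\ups^G$. By Lemma~\ref{lem:signs}, by \eqref{eq:Levi}, and by Proposition~\ref{prop:Zuckerman} for the group $L_v$,
\[
\sum_{\tau\ge\ups,\ \tau v=v}m_{\ups\tau}(t)\,\epsilon_{R_\tau^+(t)}(v)=\epsilon_{R_\ups^>(t)}(v)\sum_{\tau\in\Ic_{L_v},\ \tau\ge\ups}m_{\ups\tau}^{L_v}(t)=\epsilon_{R_\ups^>(t)}(v).
\]
In other words, we have an identity of functions on $V$,
\[
\sum_{\tau\ge\ups}m_{\ups\tau}(t)\,1_{\ak_\tau^G}\,\epsilon_{R_\tau^+(t)}=1_{\ak_\ups^G}\,\epsilon_{R_\ups^>(t)}.
\]
Multiply by $1_{\log t}$ and apply $\Eu$. By \eqref{eq:Euler}, the sum in the proposition equals $c_{\ak_\ups^G}(R_\ups^>(t),\log t)$. This is $1$ if $\ak_\ups^G=0$. If $\log t\notin\ak_G$, it is $0$ by Lemma~\ref{lem:vanish} with $x=\log_\ups t$.
\end{proof}

\subsection{The inversion formula}\label{sec:formula}
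Assume that $G$ has an elliptic involution $\tau_0$. Let $\nu:G\to Q$ be the maximal split quotient torus, so that $X^*(Q)=X\cap\ak_G$. For every $\tau$ it induces a homomorphism $\overline T_\tau\to Q(\RR)$.

\begin{theorem}\label{thm:inversion}
Let $f\in\Cc(G)$, let $\lambda\in X$ be dominant, and let $g\in C_c(Q(\RR))$. Then
\[
\int_{T_{\tau_0}(\RR)}f^G\,b\,\lambda\,(g\circ\nu)\,dt=\sum_{\tau\in\Ic}(-1)^{k_\tau+q_\tau}J_{\tau,\Psi_\tau}\bigl(f,\ \lambda\eta_\tau\,d_\tau\,(g\circ\nu)\bigr).
\]
Moreover $\lambda\eta_\tau d_\tau(g\circ\nu)=\chi u$, where $\chi$ is a unitary character with $\mu(\chi)=\mu(\lambda\eta_\tau)$ and $u$ is a bounded Borel function on $\overline T_\tau$.
\end{theorem}

\begin{proof}
On $T_\tau(\RR)$ put $\chi=\lambda\eta_\tau/|\lambda\eta_\tau|$ and $u(t)=e^{(\lambda+\rho,\log t)}d_\tau(t)g(\nu(t))$. The component of $\log t$ in $\ak_G$ is bounded on the support of $g\circ\nu$, so $u$ is bounded by \eqref{eq:ddecay}. Hence all the integrals converge absolutely. By \eqref{eq:Jm}, the right side equals
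\[
\sum_\ups\int_{T_\ups(\RR)}f^G\,b\,\lambda\,(g\circ\nu)\sum_{\tau\ge\ups}d_\tau m_{\ups\tau}\,dt.
\]
If $\ups$ is not elliptic, then $\log t\notin\ak_G$ for almost all $t\in T_\ups(\RR)$. Now apply Proposition~\ref{prop:inverse}.
\end{proof}

The right side is determined by the stable tempered characters of $f$. Indeed, $u\mapsto J_{\tau,\Psi_\tau}(f,\chi u)$ is a finite measure on $\overline T_\tau$ whose Fourier transform is $\chi'\mapsto\Theta_{\phi(\tau,\chi\chi')}(f)$.

It remains to recover $f^G$ from the left side. The kernel of $\nu$ on $T_{\tau_0}(\RR)$ is the compact torus $C=C_{\tau_0}$, with character group $\Lambda=X/X^*(Q)$. We give each coset of $C$ its invariant probability measure. Let $\Lambda^+$ be the set of dominant elements of $\Lambda$. Fix a finite set $\Omega$ of cocharacters that spans $\bk_{\tau_0}$ and consists of all the positive coroots together with some central cocharacters. Define
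\begin{equation}\label{eq:height}
|\lambda|=\sum_{\gamma\in\Omega}|\langle\lambda+\rho,\gamma\rangle|,\qquad\lambda\in\Lambda.
\end{equation}

\begin{lemma}\label{lem:Abel}
Let $s\in T_{\tau_0}(\RR)$ be regular, and let $F$ be a bounded measurable $W$-invariant function on $sC$ that is continuous at $s$. Then
\[
F(s)=\lim_{r\to1^-}|D^G(s)|^{1/2}\sum_{\lambda\in\Lambda^+}r^{|\lambda|}\ch_\lambda(s^{-1})\int_{sC}F\,b\,\lambda.
\]
The expression under the limit is bounded by $\sup|F|$.
\end{lemma}

Each term is formed with a representative of $\lambda$ in $X$ and does not depend on it. The same applies to \eqref{eq:K}.

\begin{proof}
We have $|b|=1$ on $sC$. The Fourier series of $Fb$ is $\sum_{\lambda\in\Lambda}a_\lambda\lambda^{-1}$, where $a_\lambda=\int_{sC}Fb\lambda$. Let $\mathsf P_r$ be the Poisson kernel of the unit circle. Multiplication of $a_\lambda$ by $r^{|\langle\lambda+\rho,\gamma\rangle|}$ is the operator
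\[
u\longmapsto\int_{|z|=1}u(\,\cdot\,\gamma(z))\,z^{-\langle\rho,\gamma\rangle}\,\mathsf P_r(z)\,dz.
\]
The composite of these operators is convolution with a continuous function of $L^1$-norm at most $1$, and these functions form an approximate identity as $r\to1$. Hence $\sum_\lambda r^{|\lambda|}a_\lambda\lambda(s)^{-1}$ is bounded by $\sup|F|$ and tends to $F(s)b(s)$.

Put $w\cdot\lambda=w(\lambda+\rho)-\rho$. Then $a_{w\cdot\lambda}=\det(w)a_\lambda$ and $|w\cdot\lambda|=|\lambda|$. So only the orbits of dominant weights contribute, and the orbit of $\lambda\in\Lambda^+$ contributes
\[
r^{|\lambda|}a_\lambda\ch_\lambda(s^{-1})\prod_{\alpha\in R^+}(1-\alpha(s)).
\]
The last product equals $|D^G(s)|^{1/2}b(s)$.
\end{proof}

\section{Stable Transfer}\label{sec:transfer}

We return to $H$, $G$ and $\xi$ as in the introduction. Objects indexed by $\tau$ now belong to $H$, and objects indexed by $\tta$ or $\ups$ belong to $G$. We conjugate $\xi$ so that $\xi(\widehat S)\subseteq\widehat T$. The dual homomorphism $p:T\to S$ is surjective because $\xi$ has finite kernel.

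\subsection{Reduction to tori}

\begin{lemma}\label{lem:tori}
For each $\tau\in\Ic_H$ there are $\tta\in\Ic_G$ and a unitary character $\omega_\tau$ of $T_\tta(\RR)$ with the following properties. The map $p:T_\tta\to S_\tau$ is defined over $\RR$, and for every unitary character $\chi$ of $S_\tau(\RR)$ the parameter $\xi\circ\phi(\tau,\chi)$ is equivalent to $\phi(\tta,\omega_\tau\cdot(\chi\circ p))$.
\end{lemma}

\begin{proof}
Put $\psi=\xi\circ\iota_\tau$, and write $\psi(z)=a(z)\rtimes z$ for $z\in\CC^\times$. The groups $\xi(\widehat S)$ and $a(\CC^\times)$ generate a connected commutative group of semisimple elements. Its centraliser $Z$ in $\widehat G$ is therefore connected, reductive and of maximal rank. The element $\psi(j)$ normalises $Z$, and its square acts trivially on $Z$. So it normalises a maximal torus $\widehat T'$ of $Z$ \cite[Theorem 7.5]{Ste68}. This torus contains $\xi(\widehat S)$ and $a(\CC^\times)$.

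Both $\widehat T'$ and $\widehat T$ are maximal tori in the centraliser of $\xi(\widehat S)$. Conjugating $\psi$ by an element of that centraliser, we may assume $\widehat T'=\widehat T$ without changing $\psi|_{\widehat S}$. Then $\psi(j)$ acts on $\widehat T$ by an involution $\tta$, which lies in $\Ic_G$ because $G$ is quasisplit. The image of $\psi$ lies in that of $\iota_\tta$. Hence $\psi=\iota_\tta\circ\xi_\tau$ for a tempered $L$-homomorphism $\xi_\tau:\Lgp{S_\tau}\to\Lgp{T_\tta}$ extending $\xi|_{\widehat S}$. Let $\omega_\tau$ be the character with parameter $\xi_\tau|_{W_\RR}$. The assertion follows from the functoriality of the Langlands correspondence for tori.
\end{proof}

We fix such a pair $(\tta,\omega_\tau)$ for each $\tau$. What follows holds for any choice.

\begin{remark}\label{rem:existence}
The existence theorem of \cite{Sun25} carries over to $\xi$ with finite kernel, as follows. On each connected component of $\Phi_\temp(H)$, the function $\phi\mapsto\Theta_{\xi\circ\phi}(f)$ is the Fourier transform of a measure on some $\ak_\tau$, by Lemma~\ref{lem:tori} and Theorem~\ref{thm:character}. The moments of this measure are bounded independently of the component, so each derivative of the function is bounded. The infinitesimal character of $\xi\circ\phi$ is an injective affine function of that of $\phi$. Applying the centre of the enveloping algebra to $f$ therefore shows that the function is rapidly decreasing. The interpolation inequalities for derivatives on unit balls give the same decay for its derivatives. The stable Paley--Wiener theorem \cite[\S4.4]{Sun25} now provides a matching function $h$ and shows that $h^H$ is unique.
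\end{remark}

From now on $f\in\Cc(G)$ and $h\in\Cc(H)$ are matching functions.

\begin{proposition}\label{prop:measures}
Let $\chi$ be a unitary character of $S_\tau(\RR)$. Suppose that $\mu(\chi)$ is strictly $\Psi'$-dominant and that $\mu(\omega_\tau\cdot(\chi\circ p))$ is weakly $\Psi$-dominant. Then for every bounded Borel function $u$ on $\overline S_\tau$,
\[
J_{\tau,\Psi'}(h,\chi u)=J_{\tta,\Psi}\bigl(f,\ \omega_\tau\cdot((\chi u)\circ p)\bigr).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:decay} and the decay of $h^H$ and $f^G$, each side is the integral of $u$ against a finite complex measure on the locally compact abelian group $\overline S_\tau$. Let $u$ be a unitary character of this group. Multiplying $\chi$ by $u$ changes neither of the two vectors $\mu$. By Theorem~\ref{thm:character}(2) and Lemma~\ref{lem:tori}, the identity is then \eqref{eq:match} for $\phi=\phi(\tau,\chi u)$. So the two measures have the same Fourier transform.
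\end{proof}

\subsection{The transfer formula}
Assume that $H$ has an elliptic involution $\tau_0$, and use the notation of \S\ref{sec:formula} for $H$. Fix a Haar measure on $Q(\RR)$. We give $S_{\tau_0}(\RR)$ the Haar measure for which the non-empty fibres of $\nu$ have volume one. For $\ups\le\tta$, the homomorphism $\nu\circ p:T_\ups\to Q$ is surjective. It is defined over $\RR$, since a character fixed by $\tta$ is fixed by $\ups$. We give its fibres $T_\ups(\RR)_s$ the quotient of $dt$ by the measure on $Q(\RR)$.

For a $\tta$-imaginary root $\alpha$ of $G$, define an integer-valued affine function on $\Lambda$ by
\[
\ell_\alpha(\lambda)=\langle\lambda,p\circ\alpha^\vee\rangle+\bigl\langle\mu(\omega_\tau\cdot(\eta_\tau\circ p)),\alpha^\vee\bigr\rangle=\bigl\langle\mu(\omega_\tau\cdot((\lambda\eta_\tau)\circ p)),\alpha^\vee\bigr\rangle.
\]
For a positive system $\Psi$ of $\tta$-imaginary roots put
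\begin{equation}\label{eq:Lambda}
\Lambda_\tau(\Psi)=\bigl\{\lambda\in\Lambda^+:\ \ell_\alpha(\lambda)\ge0\text{ for }\alpha\in\Psi\cap\Psi_\tta,\ \ \ell_\alpha(\lambda)\ge1\text{ for }\alpha\in\Psi\setminus\Psi_\tta\bigr\}.
\end{equation}
These sets partition $\Lambda^+$. Indeed, $\lambda\in\Lambda_\tau(\Psi)$ exactly when $\mu(\omega_\tau\cdot((\lambda\eta_\tau)\circ p))+\varepsilon\rho_\tta$ is strictly $\Psi$-dominant for small $\varepsilon>0$. Finally, for $t\in T_\tta^\flat$ regular in $M_\tta$, put
\begin{equation}\label{eq:Delta}
\Delta_\tau(t)=(-1)^{k_\tau+q_\tau+q_\tta}\,b_\tta(t)\,\omega_\tau(t)\,\eta_\tau(p(t))\,d_\tau(p(t)).
\end{equation}

\begin{lemma}\label{lem:bound}
Let $s\in S_{\tau_0}(\RR)$, $t\in T_\ups(\RR)_s$ and $\lambda\in\Lambda_\tau(\Psi)$. If $e_{\ups\tta}(t,\Psi)\ne0$, then
\[
|\Delta_\tau(t)\,\lambda(p(t)/s)|\le|d_\tau(p(t))|.
\]
\end{lemma}

\begin{proof}
Put $\mu=\mu(\omega_\tau\cdot((\lambda\eta_\tau)\circ p))$, which is weakly $\Psi$-dominant. The projection of $\log p(t)$ to $\ak_H$ is $\log s$. So the left side equals
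\[
|d_\tau(p(t))|\ e^{(\mu,\log t)}\ e^{(\lambda+\rho,\log_\tau p(t))}.
\]
Now apply \eqref{eq:decay} for $G$ and \eqref{eq:ddecay} for $H$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:main}]
Let $\lambda$ be a dominant weight of $H$, and for each $\tau$ let $\Psi$ be the system with $\lambda\in\Lambda_\tau(\Psi)$. Apply Theorem~\ref{thm:inversion} to $h$, and then Proposition~\ref{prop:measures} to each term. For $g\in C_c(Q(\RR))$ we obtain
\[
\int_{S_{\tau_0}(\RR)}h^H\,b\,\lambda\,(g\circ\nu)=\sum_\tau\sum_{\ups\le\tta}\int_{T_\ups(\RR)}f^G(t)\,\Delta_\tau(t)\,e_{\ups\tta}(t,\Psi)\,\lambda(p(t))\,g(\nu(p(t)))\,dt.
\]
Hence the corresponding integrals over the fibres of $\nu$ and $\nu\circ p$ agree above almost every point of $Q(\RR)$.

We claim that these fibre integrals are continuous on $Q(\RR)$. Since $p$ maps $\ak_\tta$ onto $\ak_\tau$, there is a subspace $\mathfrak c\subseteq\ak_\tta$ that maps isomorphically onto $\ak_H$. Translation by $\exp\mathfrak c$ carries a given fibre to all nearby fibres. It preserves the set of $M_\tta$-regular elements, which therefore has full measure in every fibre. It fixes $e_{\ups\tta}$, $b_\tta$ and $d_\tau\circ p$, and the remaining factors other than $f^G$ are quasicharacters. Finally, $f^G$ is rapidly decreasing and continuous at $M_\tta$-regular elements, by \S\ref{sec:orbital}. So the claim for the right side follows by dominated convergence. For the left side, translate by $\exp\ak_H$.

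Thus for every $s\in S_{\tau_0}(\RR)$,
\[
\int_{sC}h^H\,b\,\lambda=\sum_\tau\sum_{\ups\le\tta}\int_{T_\ups(\RR)_s}f^G(t)\,\Delta_\tau(t)\,e_{\ups\tta}(t,\Psi)\,\lambda(p(t))\,dt.
\]
Substitute this in Lemma~\ref{lem:Abel} with $F=h^H$. By \eqref{eq:Weyl}, we have $|D^H(s)|^{1/2}|\ch_\lambda(s^{-1})|\le|W_H||\lambda(s)|^{-1}$. The functions $d_\tau$ and $e_{\ups\tta}$ take finitely many values, and $\sum_\lambda r^{|\lambda|}<\infty$. So Lemma~\ref{lem:bound} gives absolute convergence, and we may interchange the sum over $\lambda$ with the integrals.
\end{proof}

\subsection{Rationality and singularities}\label{sec:rational}
Consider the hyperplanes in $\Lambda\otimes\RR$ defined by the cocharacters $\gamma\in\Omega$ and by the non-zero cocharacters $p\circ\alpha^\vee$, where $\alpha\in\Psi_\tta$ and $\tau\in\Ic_H$. Let $\Bc$ be the finite set of primitive vectors of $\Lambda$ that span one-dimensional intersections of these hyperplanes, the empty intersection being allowed. For $\beta\in\Bc$ put $n_\beta=\sum_{\gamma\in\Omega}|\langle\beta,\gamma\rangle|>0$.

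Divide $\Lambda_\tau(\Psi)$ according to whether $\langle\lambda,\gamma\rangle\ge0$ or $\langle\lambda,\gamma\rangle\le-1$, for each central $\gamma\in\Omega$. Each non-empty piece $\Pi$ is the set of lattice points of a rational polyhedron containing no line, and $|\lambda|$ is affine on it. The edges of the recession cone are generated by a subset $\Bc_\Pi\subseteq\Bc$. By the Minkowski--Weyl theorem, $\Pi$ is a finite union of translates of the monoid generated by $\Bc_\Pi$. The theorem of Hilbert and Serre on graded modules therefore gives a Laurent polynomial $N_\Pi$ such that
\begin{equation}\label{eq:Z}
Z_\Pi(r,y):=\sum_{\lambda\in\Pi}r^{|\lambda|}\lambda(y)=\frac{N_\Pi(r,y)}{\prod_{\beta\in\Bc_\Pi}(1-r^{n_\beta}\beta(y))}.
\end{equation}
This holds for $0<r<1$ and all $y\in\ker(\nu|_S)$ with $|\beta(y)|\le1$ for $\beta\in\Bc_\Pi$. If $\Delta_\tau(t)e_{\ups\tta}(t,\Psi)\ne0$, then $y=p(t)/w's$ satisfies this condition for every $w'\in W_H$, because $\lambda(y)$ is bounded on $\Pi$ by Lemma~\ref{lem:bound}. By \eqref{eq:Weyl},
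\begin{equation}\label{eq:Zsum}
\sum_{\lambda\in\Pi}r^{|\lambda|}\ch_\lambda(s^{-1})\lambda(p(t))=\sum_{w'\in W_H}\frac{Z_\Pi(r,p(t)/w's)}{\prod_{\alpha\in R_H^+}(1-\alpha(w's))}.
\end{equation}
This completes the proof of Theorem~\ref{mainthm}.

\begin{proof}[Proof of Theorem~\ref{singthm}]
For $u\in C_c^\infty(T_\ups(\RR)_\reg)$, the sum of the $W_G$-translates of $u$ equals $f^G$ for some $f\in C_c^\infty(G(\RR))$. By definition, $\Kc$ is the kernel of the map sending $u$ to the restriction of $\Tc_\xi f^G$. The convergence in \eqref{eq:main} is bounded, by Lemma~\ref{lem:Abel}. So $\Kc$ is the limit in the sense of distributions of
\[
|D^H(s)|^{1/2}\sum_{w\in W_G}\ \sum_{\tau\,:\,w\ups w^{-1}\le\tta}\Delta_\tau(wt)\,K^r_{w\ups w^{-1},\tau}(s,wt)\,\delta\bigl(\nu(p(wt))/\nu(s)\bigr).
\]
By \eqref{eq:Z} and \eqref{eq:Zsum}, off $\Pc$ the limit is obtained by putting $r=1$. Collecting the terms with $\nu\circ p\circ w=\varphi$ defines $\Theta_\varphi$ almost everywhere.

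Let $U$ be a connected component of $T_\ups(\RR)_\reg$. On $U$ the integers $e$ are constant, and $\Delta_\tau(wt)$ is an exponential function times $d_\tau(p(wt))$. The latter is locally constant off finitely many walls of the form $l(\log t)=0$, with $l$ a non-zero linear form on $\ak_\ups$. Call the components of the complement of these walls in $U$ \emph{cells}. For a cell $A$, let $\Theta_\varphi^A$ be the expression obtained from $\Theta_\varphi$ by fixing each $d_\tau(p(wt))$ at its value on $A$. It makes sense over all of $U$, it has the form stated in the theorem, and it is real analytic off $\Pc$. We must show that $\Theta^A_\varphi=\Theta^{A'}_\varphi$ for cells $A$ and $A'$ that are adjacent along a wall $l(\log t)=0$.

We use the differential equations of $\Kc$. Let $z\in\Sym(V_\CC)^{W_G}$. The infinitesimal character of $\xi\circ\phi$ is an affine function of that of $\phi$. So \eqref{eq:match} and \S\ref{sec:orbital} give a constant coefficient operator $z^H$ in the variable $s$, of order at most that of $z$, such that $z\Kc=z^H\Kc$. Choose an invariant vector field $Y$ on $T_\ups(\RR)$ transverse to the wall. Expanding $\prod_{w\in W_G}(Y-wY)=0$ gives a relation $Y^N+\sum_{k=1}^Nz_kY^{N-k}=0$, with $z_k$ invariant and of degree $k$. Therefore $\Kc$ is annihilated by
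\[
P=Y^N+\sum_{k=1}^Nz_k^HY^{N-k}.
\]
The conormal of the wall has no component in the variable $s$. Hence the wall is non-characteristic for $P$.

To remove the delta functions, let $\zeta\in\ak_H$ and put
\[
\Kc_\zeta(s,t)=\int_{\ak_H}\Kc(s\exp x,t)\,e^{i(\zeta,x)}\,dx.
\]
This is defined because $\nu(s)$ is bounded on the support of $\Kc$ when $t$ is bounded, and $P\Kc_\zeta=0$. The set $\Pc'=\Pc\cdot\exp\ak_H$ is closed, and for each $t$ it is nowhere dense in the variable $s$. Off $\Pc'$ the distribution $\Kc_\zeta$ is a locally bounded function. For a suitable normalisation of $dx$, it is given over $A$ by
\[
F_\zeta^A(s,t)=\sum_\varphi e^{i(\zeta,x_\varphi)}\,\Theta_\varphi^A(s\exp x_\varphi,t).
\]
Here $x_\varphi\in\ak_H$ solves $\nu(s\exp x_\varphi)=\varphi(t)$. A term is omitted if there is no solution, which is a locally constant condition.

Let $t_0$ be a generic point of the common wall of $A$ and $A'$, and let $s_0$ be regular with $(s_0,t_0)\notin\Pc'$. Near $(s_0,t_0)$ the function $F_\zeta^{A'}$ is real analytic, so it is annihilated by $P$. Thus $\Kc_\zeta-F^{A'}_\zeta$ is annihilated by $P$ and vanishes on one side of a non-characteristic hypersurface. By Holmgren's theorem \cite[Theorem 8.6.5]{Hor90}, it vanishes near $(s_0,t_0)$. So $F_\zeta^A=F_\zeta^{A'}$ there. Both sides are quotients of real analytic functions, and $s_0$ can be taken in any component of the regular set. Hence they agree identically.

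For generic $t$ the vectors $x_\varphi$ are distinct. Since $\zeta$ is arbitrary, we conclude that $\Theta_\varphi^A=\Theta_\varphi^{A'}$ for each $\varphi$.
\end{proof}

\subsection{Lifting of characters}
Apply Theorem~\ref{mainthm} to each Levi subgroup $M_\tau$ of $H$. For $r<1$, the expressions under the limit define a function
\[
(\Tc_\xi^rf^G)(\delta_H)=\int\Kc^r(\delta_H,\delta_G)f^G(\delta_G)\,d\delta_G
\]
on all strongly regular stable classes of $H$. The measures on stable classes are those of \eqref{eq:integration}. For fixed $\delta_G$, the kernel $\Kc^r(\delta_H,\delta_G)\,d\delta_H$ is a finite measure carried by finitely many cosets of the tori $C_\tau$.

\begin{corollary}\label{cor:characters}
Let $\phi\in\Phi_\temp(H)$. For almost all $\delta_G$,
\[
|D^G(\delta_G)|^{1/2}\Theta_{\xi\circ\phi}(\delta_G)=\lim_{r\to1^-}\int|D^H(\delta_H)|^{1/2}\Theta_\phi(\delta_H)\,\Kc^r(\delta_H,\delta_G)\,d\delta_H.
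\]
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:character}, the function $|D^H|^{1/2}\Theta_\phi$ is bounded, and on each coset of $C_\tau$ it is $b_\tau$ times a trigonometric polynomial with exponents in a fixed finite set. So only finitely many $\lambda$ contribute to the integral. It is therefore a polynomial in $r$ of bounded degree, and its coefficients are bounded in $\delta_G$ by Lemma~\ref{lem:bound}. Integrating it against $f^G$ gives $\int|D^H|^{1/2}\Theta_\phi\,\Tc_\xi^rf^G$. By Lemma~\ref{lem:Abel} and dominated convergence, this tends to $\Theta_\phi(h)=\Theta_{\xi\circ\phi}(f)$. Since $f$ is arbitrary, the corollary follows.
\end{proof}

\subsection{Examples}

\subsubsection{Compact Cartan subgroups}
Let $G$ be semisimple, simply connected and quasisplit, with a compact maximal torus $T_{\ups_0}$. Take $H=T_{\ups_0}$, and let $\xi$ be the twist of $\iota_{\ups_0}$ by the character $-\rho$. Then $p$ is the identity and $\ell_\alpha(\lambda)=\langle\lambda,\alpha^\vee\rangle$. Take $\Omega$ to be the set of positive coroots of $G$. Let $\alpha_i$ and $\varpi_i$ be the simple roots and fundamental weights. Put $\varepsilon_{w,i}=1$ if $w\alpha_i<0$, and $\varepsilon_{w,i}=0$ otherwise. For $\Psi=wR^+$, the set \eqref{eq:Lambda} consists of the weights $\sum_im_iw\varpi_i$ with $m_i\ge\varepsilon_{w,i}$. Hence
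\[
(\Tc_\xi f^G)(s)=(-1)^{q_{\ups_0}}\lim_{r\to1^-}\sum_{\ups\in\Ic_G}\int_{T_\ups(\RR)}f^G(t)\,\frac{b(t)}{\rho(t)}\sum_{w\in W}e_{\ups\ups_0}(t,wR^+)\prod_i\frac{x_{w,i}^{\varepsilon_{w,i}}}{1-x_{w,i}}\,dt,
\]
where $x_{w,i}=r^{\langle\varpi_i,2\rho^\vee\rangle}(w\varpi_i)(t/s)$.

For $G=\SL_2$ and $r=1$, the sum over $w$ equals $2/(1-t/s)$ on both maximal tori. Adding the contributions of $t$ and $t^{-1}$, we obtain the kernel
\[
|D^G(t)|^{1/2}\,\frac{2}{\tr t-\tr s}
\]
of Gelfand and Graev.

\subsubsection{Symmetric powers}
Let $H=\GL_2$, $G=\GL_{n+1}$ and $\xi=\Sym^n$, with $n\ge1$. For $t=(t_0,\dots,t_n)$ we have
\[
p(t)=(y_1,y_2)=\Bigl(\prod_it_i^{\,n-i},\ \prod_it_i^{\,i}\Bigr),
\]
and $T_\ups(\RR)_s$ is defined by $(\det t)^n=\det s$. For a subset $I$ of $\{i:0\le i<n/2\}$, let $T_I$ be the following real form of $T$. The coordinates $t_i$ and $t_{n-i}$ are real for $i\in I$ and are complex conjugate otherwise. The middle coordinate, if there is one, is real. Let $T_{\mathrm{spl}}$ be the split form. For $t\in T_I(\RR)$ put
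\[
\kappa_I(t)=2^{|I|}\prod_{0\le i<n/2}\frac{|t_{n-i}-t_i|}{t_{n-i}-t_i}
\]
if $0<t_i/t_{n-i}<1$ for all $i\in I$, and put $\kappa_I(t)=0$ otherwise.

\begin{corollary}
Let $s\in\GL_2(\RR)$ have non-real eigenvalues $s_1$ and $s_2$. Then
\[
\frac{(\Tc_\xi f^G)(s)}{|s_1-s_2|}=\int_{T_{\mathrm{spl}}(\RR)_s}\frac{f^G(t)\,dt}{|\tr s-y_1-y_2|}+\lim_{r\to1^-}\sum_I\int_{T_I(\RR)_s}\frac{\kappa_I(t)f^G(t)\,dt}{\tr s-ry_1-r^{-1}y_2}.
\]
\end{corollary}

\begin{proof}
The set $\Lambda^+$ is represented by the weights $\lambda=(k,0)$ with $k\ge0$, and $|\lambda|=k+1$. When $y_1y_2=\det s$, we have $|D^H(s)|^{1/2}=|s_1-s_2|(y_1y_2)^{-1/2}$ and
\[
\sum_{k\ge0}r^{k+1}\ch_\lambda(s^{-1})\,y_1^k=\frac{y_2}{ry_1+r^{-1}y_2-\tr s}.
\]

Let $\tau$ be split. Then $\tta$ is split and $\omega_\tau=1$. Also $\eta_\tau=|y_1/y_2|^{1/2}$, and almost everywhere on the fibre $d_\tau$ is twice the characteristic function of $0<y_1/y_2<1$. The denominator above has the sign of $y_2$, and it is bounded away from zero because $|\tr s|<2(y_1y_2)^{1/2}$. So we may put $r=1$. Reversing the coordinates of $t$ interchanges $y_1$ and $y_2$, and we obtain the first integral.

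Let $\tau$ be elliptic. Then $\tta$ reverses the coordinates, and the tori $T_\ups$ with $\ups\le\tta$ are the $T_I$. The parameter $\phi(\tau,\chi)$ is induced from the character $\chi(z)z/|z|$ of $\CC^\times$. Decomposing its $n$th symmetric power gives
\[
\omega_\tau(t)=\frac{y_1}{(y_1y_2)^{1/2}}\prod_{0\le i<n/2}\frac{(t_it_{n-i})^{1/2}}{t_i}.
\]
For the root $t_i/t_{n-i}$ we have $\ell_\alpha(\lambda)=(n-2i)(k+1)>0$, so only $\Psi=\Psi_\tta$ occurs. Since $q_\tau=1$ and $q_\tta=\lceil n/2\rceil$, we find
\[
\Delta_\tau(t)\,e_{\ups\tta}(t,\Psi_\tta)=-\kappa_I(t)\,y_1(y_1y_2)^{-1/2}.
\]
This gives the remaining terms.
\end{proof}

Complex conjugation multiplies $\kappa_\emptyset$ by $(-1)^{\lceil n/2\rceil}$. The term $I=\emptyset$ is therefore a principal value integral when $n\equiv0,3\pmod4$, and it is supported on $y_1+y_2=\tr s$ when $n\equiv1,2\pmod4$. For $n=1$ the two integrals over the split torus cancel, and the remaining term is $f^G(s)$, as it must be.

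\end{document}
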